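\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Local equivalence at elliptic complex tangents]
{Local equivalence at elliptic complex tangents with vanishing Bishop invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Moser and Webster solved the equivalence problem for real analytic
$n$-dimensional submanifolds of $\C^n$ at an elliptic complex tangent with
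nonzero Bishop invariant. For vanishing invariant, Moser and Huang--Yin solved
it for surfaces. We treat the vanishing case in every dimension, using
normalizations which respect the discs of the local hull. If the Moser invariant
is finite, we obtain a convergent normal form and find all transformations
between normal forms. It follows that formal equivalence implies biholomorphic
equivalence. If the Moser invariant is infinite and $n\geq 3$, this implication
is false: we construct a formal class which contains a continuum of
biholomorphic classes. We also show that Moser's harmonic form can always be
reached by a convergent transformation.
\end{abstract}

\section{Introduction}

A real analytic $n$-dimensional submanifold $M\subset\C^n$ has no local
invariants at its totally real points. Invariants appear at complex tangents.
The first one is the number $\gamma\geq 0$ introduced by Bishop (\cite{Bi}), and
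the point is called elliptic if $\gamma<\frac12$. The local equivalence problem
asks for a biholomorphic classification of such germs. A basic part of it is to
decide whether formal invariants suffice.

We write the coordinates as $(z,u)$, where $u=(w,t)\in\C\times\C^{n-2}$. For
$0<\gamma<\frac12$, Moser and Webster (\cite{MW}) brought $M$ by a convergent
transformation to the form
$$w=z\bar z+\gamma(u)(z^2+\bar z^2),\qquad u\in\R^{n-1}.$$
This reduces the problem to the classification of the function $\gamma(u)$, and
formal equivalence then implies biholomorphic equivalence. At hyperbolic points
the implication fails (\cite{Go}).

The method of \cite{MW} depends on a pair of involutions which do not exist
when $\gamma=0$. For surfaces, Moser (\cite{M}) obtained in this case a formal
equation $w=z\bar z+2\re\varphi(z)$. The order $s$ of $\varphi$ is the Moser
invariant, and he proved convergence when $s=\infty$. Huang and Krantz
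(\cite{HK}), and Huang (\cite{H}) in every dimension, showed that the local hull
of $M$ is real analytic up to the boundary. Huang and Yin (\cite{HY}) found a
complete formal normal form for surfaces with $s<\infty$, and proved that formal
equivalences between such surfaces converge. Convergence of the normal forms
themselves was left open in \cite{M} and \cite{HY}. For $n\geq3$ and $\gamma=0$,
the one remaining elliptic case, to our knowledge no classification has been
available, nor has it been known whether formal equivalence implies
biholomorphic equivalence. We refer to \cite{GS} for a survey of the subject.

In this paper we answer the last question, and classify all germs with
$s<\infty$. The approach has a parallel in the work of Kol\'a\v r on symmetric
hypersurfaces (\cite{Ko}). He replaced the usual normalization conditions by
conditions which the symmetries preserve. For tubes the resulting normal form
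converges, and only linear maps remain. He then used its uniqueness to control a
second normalization, made for a class of symmetric hypersurfaces. Our model
$w=z\bar z$, $u\in\R^{n-1}$, has an infinite dimensional group of symmetries,
which permute the discs $u=\mathrm{const}$. The normal form of \cite{HY} keeps
$w$ out of the right hand side, and so ties different discs together. Our main
normalizations are imposed on each disc separately. Hence real changes of $u$ act
on them directly.

Section 2 fixes notation and gives a convergence lemma. In Section 3 we show
that Moser's form can be reached by a convergent transformation, in every
dimension and for every $s$.

In Section 4 we prove that every $M$ with $\gamma=0$ and $s<\infty$ is
biholomorphically equivalent to
$$w=z\bar z+2\re\Big(z^s+\sum_{j=2}^{s-1}c_j(w,t)z^j\Big),\qquad
(w,t)\in\R^{n-1},$$
with convergent coefficients $c_j$. Section 5 shows that the only freedom left
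is a rotation of $z$ by an $s$-th root of unity and a real change of $t$. As a
consequence, formal equivalence implies biholomorphic equivalence whenever
$s<\infty$.

In Section 6 we construct a second normal form, for manifolds with $s=\infty$
which are invariant under $z\mapsto -z$. It is used in Section 7 to prove that
for every $n\geq3$ there is a continuum of real analytic germs with $\gamma=0$
which are formally equivalent and pairwise biholomorphically inequivalent. Thus
the result known for elliptic surfaces fails in every higher dimension. We do
not classify all germs with $s=\infty$, and we do not decide whether the
particular normal form of \cite{HY} converges.

The divergence in Section 7 is caused neither by small divisors, as in
\cite{Go}, nor by irregular differential equations, as in \cite{KS}. It is of the
kind discovered by Gabrielov (\cite{Ga}), and our use of the exponential
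function on a blow-up follows his example. Division with norm estimates,
combined with the implicit function theorem, is a standard tool of singularity
theory (\cite{Gr}, \cite{HM}).

\section{Preliminaries}

Let $M\subset\C^n$, $n\geq2$, be real analytic of dimension $n$, with a complex
tangent at the origin and $\gamma=0$. In suitable coordinates (\cite{Bi},
\cite{MW}) it is given by
\begin{equation}\label{M}
w=z\bar z+E(z,\bar z,\re t),\qquad \im t=E'(z,\bar z,\re t),
\end{equation}
where $E'$ is real valued and $E,E'$ vanish to third order. We replace $\bar z$
by an independent variable $\zeta$. Unless stated otherwise, $z$ and $\zeta$ have
weight one and every component of $u=(w,t)$ has weight two. We write $\wt F>d$ if
all monomials of $F$ have weight greater than $d$. We will use only that
$\wt E>2$ and $\wt E'>2$, and we also admit formal $E,E'$.

A bar over a power series conjugates its coefficients. We put
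$$F^*(z,\zeta,u)=\bar F(\zeta,z,u),$$
and call $F$ real if $F^*=F$. In particular, $f^*=\bar f(\zeta,u)$ for
$f=f(z,u)$. For a series in $u$ alone, $\re$ and $\im$ are applied to the
coefficients.

Let $\rho$ be a real series with $\wt(\rho-z\zeta+w)>2$. We call
$$M(\rho)=\{(z,u)\in\C\times\R^{n-1}\ |\ \rho(z,\bar z,u)=0\}$$
a flat manifold. Solving for $w$ puts it in the form (\ref{M}) with $E'=0$. Its
complexification is the hypersurface $\rho(z,\zeta,u)=0$.

A formal equivalence is an invertible formal map $H$ of $(\C^n,0)$ such that
$(H,\bar H)$ pulls back the defining ideal of the target into that of the source.
If the source is $M(\rho)$, this means that the equations of the target, evaluated
at $(H(z,u),\bar H(\zeta,u))$, are divisible by $\rho$. For analytic manifolds, a
convergent formal equivalence is a biholomorphic equivalence.

The complexification of $M$ projects to $\C^n$. The Moser invariant
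$s\in\{3,4,\dots,\infty\}$ is the dimension of the local ring of the fibre over
the origin. It is a formal invariant. For $M(\rho)$ it is the order of
$\rho(0,\zeta,0)$, so for $n=2$ it is the invariant of \cite{M}.

Choose a positive radius for each variable, the same for $z$ and $\zeta$. The norm
of a series is the sum of the absolute values of its terms, evaluated at these
radii. The series of finite norm form a Banach algebra, on which $*$ is an
isometry.

\begin{lemma}\label{div}
Every formal series $F(z,\zeta,u)$ can be written uniquely as
$$F=U\,(z\zeta-w)+a(z,u)+b(\zeta,u)+c(u),\qquad a(0,u)=b(0,u)=0.$$
If $F$ is real, then $U$ and $c$ are real and $b=a^*$. Let $w$ have radius
$\frac12$ and the other variables radius one. If $F$ has finite norm, so do
$U,a,b,c$.
\end{lemma}

\begin{proof}
Let $DF$ be the sum of the terms of $F$ divisible by $z\zeta$, divided by
$z\zeta$. The required identity holds if and only if $U=DF+D(wU)$. The operator
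$U\mapsto D(wU)$ preserves weight and has norm at most $\frac12$. Hence the
equation is uniquely solvable in each weight, and also in the Banach algebra. The
statement on reality follows from uniqueness.
\end{proof}

\begin{lemma}\label{real}
Every formal equivalence between flat manifolds $M(\rho)$ and $M(\rho')$ has the
form $z'=F(z,u)$, $u'=G(u)$, where $G$ is real and $\rho'(F,F^*,G)$ is divisible
by $\rho$.
\end{lemma}

\begin{proof}
Let $g(z,u)$ be a component of $u'$. Then $\rho$ divides $g-g^*$. Suppose that
$g-\re g(0,u)\neq0$, and let $g_\nu$ be its part of lowest weight. Then
$z\zeta-w$ divides $g_\nu-g_\nu^*$. By Lemma \ref{div}, $g_\nu$ is a real series
in $u$ alone. Since $\re g_\nu(0,u)=0$, this is a contradiction.
\end{proof}

All our normal forms will be obtained from the next lemma. Let $X$ be a finite set
of variables with positive integer weights, where $*$ exchanges $z$ and $\zeta$
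and fixes the other variables. Consider a system of equations
\begin{equation}\label{sys}
\cF(X,Y,Y^*)=0
\end{equation}
for unknown series $Y=(Y_1,\dots,Y_m)$ in $X$. Here $\cF$ is a tuple of power
series, and the symbols $Y_i$, $Y_i^*$ are given an integer weight $d_i\geq0$.

Let $\cY$ be a real vector space of tuples $Y$ with $\wt Y_i>d_i$, and let $\cZ$ be
a real vector space of tuples $Z$ with $\wt Z>d$. For $\nu\geq1$, denote by
$Y^{(\nu)}$ the tuple of the parts of weight $d_i+\nu$, and by $Z^{(\nu)}$ the part
of weight $d+\nu$. We assume that a tuple belongs to $\cY$, or to $\cZ$, if and
only if all these parts do.

\begin{lemma}\label{conv}
Assume the following.
\begin{enumerate}
\item[(a)] All terms of $\cF$ have weight at least $d$, and each term of weight $d$
contains a component of $Y$ or $Y^*$.
\item[(b)] $\cF(X,Y,Y^*)\in\cZ$ for every $Y\in\cY$.
\item[(c)] The sum $L$ of the terms of weight $d$ which are linear in $(Y,Y^*)$
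defines a bijection from $\cY$ to $\cZ$.
\end{enumerate}
Then (\ref{sys}) has exactly one solution in $\cY$. This solution converges if
$\cF$ converges and, for some choice of radii, $L^{-1}$ preserves finiteness of the
norm.
\end{lemma}

\begin{proof}
By (a), the part of weight $d+\nu$ of $\cF(X,Y,Y^*)$ is the sum of $LY^{(\nu)}$ and
an expression in the $Y^{(\mu)}$ with $\mu<\nu$. That expression lies in $\cZ$, by
(b) applied to a truncation of $Y$. So (c) determines the $Y^{(\nu)}$ uniquely, by
induction.

Now let $\cF$ converge. Multiply each of its terms of weight $d+\nu$ by
$\varepsilon^\nu$, and call the result $\cF_\varepsilon$. For real
$\varepsilon\neq0$, the equation $\cF_\varepsilon=0$ arises from (\ref{sys}) by a
weighted dilation of the variables and of the unknowns. Such dilations preserve
$\cY$ and $\cZ$. Let $\cY_1$, $\cZ_1$ be the real Banach spaces formed by the
elements of finite norm. Then $(\varepsilon,Y)\mapsto\cF_\varepsilon(X,Y,Y^*)$ is a
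real analytic map from a neighbourhood of zero in $\R\times\cY_1$ to $\cZ_1$. It
vanishes at $(0,0)$, and its derivative in $Y$ there is the isomorphism $L$. The
implicit function theorem gives a solution in $\cY_1$ for small $\varepsilon>0$.
Undoing the dilation, we obtain a convergent solution of (\ref{sys}) in $\cY$.
\end{proof}

\section{A harmonic normal form}

We begin with a normal form which applies for every value of $s$.

\begin{definition}
A flat manifold is in harmonic normal form if it is defined by
$$\rho_\varphi=z\zeta+\varphi+\varphi^*-w,$$
where $\varphi=\varphi(z,t)$ is divisible by $z^2$ and $\wt\varphi>2$.
\end{definition}

We consider transformations
$$H=\big(z+f(z,u),\ w+g(z,u),\ t+k(z,u)\big)$$
with $\wt f>1$, $\wt g>2$, $\wt k>2$. They are all invertible. We call $H$
normalized if $f(0,w,t)$ and $\re g(0,w,t)$ do not depend on $w$, and
$$\im f_z(0,u)=0,\qquad \re k(0,u)=0.$$

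\begin{proposition}\label{harm}
For every formal manifold $M$ of the form (\ref{M}) there is a unique pair
$(\varphi,H)$ such that $H$ is a normalized formal equivalence from
$M(\rho_\varphi)$ to $M$. If $M$ is real analytic, then $\varphi$ and $H$ converge.
\end{proposition}

\begin{proof}
We treat the quotients by $\rho_\varphi$ as additional unknowns. The condition on
$(\varphi,H)$ then reads
\begin{align*}
w+g-(z+f)(\zeta+f^*)-E+(1+U)\rho_\varphi&=0,\\
\tfrac1{2i}(k-k^*)-E'+U'\rho_\varphi&=0,
\end{align*}
where $E$ and $E'$ are evaluated at $(z+f,\ \zeta+f^*,\ t+\frac12(k+k^*))$. In any
solution, $U$ and $U'$ have no constant term and $U'$ is real.

We apply Lemma \ref{conv} with $d=2$. The unknown $f$ gets weight one, $g,k,\varphi$
get weight two, and $U,U'$ get weight zero. The space $\cY$ is defined by the
conditions listed above. The space $\cZ$ consists of the pairs $(Z,Z')$ of weight
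greater than two with $Z'$ real. Conditions (a) and (b) are clear. The equation
$LY=(Z,Z')$ is
\begin{align*}
g+\varphi+\varphi^*-\zeta f-zf^*+U(z\zeta-w)&=Z,\\
\tfrac1{2i}(k-k^*)+U'(z\zeta-w)&=Z'.
\end{align*}

If $a+a^*+c$ is the remainder of $Z'$ in Lemma \ref{div}, the second equation has
the unique solution $k=2ia+ic$. In the same way, $\frac1{2i}(Z-Z^*)$ determines
$g-g_0$, where $g_0(t)=\re g(0,w,t)$. It remains to solve
$$g_0+\varphi+\varphi^*-\zeta f-zf^*\equiv a+a^*+c \pmod{z\zeta-w}$$
for a given real remainder $a+a^*+c$. Write $f=f_0(t)+zf_1(u)+z^2f_2(z,u)$, with
$f_1$ real. The congruence becomes
$$c=g_0(t)-2wf_1(u),\qquad a=\varphi(z,t)-z\bar f_0(t)-wzf_2(z,u).$$
These equations determine $g_0,f_1,\varphi,f_0,f_2$ uniquely, and $U,U'$ are then
obtained by division. Each step respects weights and, with the radii of Lemma
\ref{div}, preserves finiteness of the norm.
\end{proof}

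\begin{remark}
For $n=2$ and $s=\infty$ we get $\varphi=0$, which is Moser's theorem \cite{M}. The
proposition also reproves that $M$ can be flattened (\cite{HK}, \cite{H}).
\end{remark}

By uniqueness, the normal form respects the reflection in $z$.

\begin{corollary}\label{sym}
Let $M=M(\rho)$ be flat, with $\rho(-z,-\zeta,u)=\rho(z,\zeta,u)$ and
$\rho(0,0,0,t)=0$. Then $\varphi$ is even in $z$, and $H=(zp(z,u),u)$, where $p$ is
even in $z$, $p(0,u)$ is real and $p(0)=1$. If moreover $\rho=z\zeta-w$ for $t=0$,
then $\varphi(z,0)=0$.
\end{corollary}

\begin{proof}
By Lemma \ref{real} and the normalization, $k=0$ and $g=g(t)$. Conjugating $H$ by
$z\mapsto-z$ gives another normalized solution, so $f$ is odd and $\varphi$ is
even. Now $H$ sends $(0,0,t)$ to $(0,g(t),t)$, and $\rho(0,0,w,t)$ is $w$ times a
unit. Hence $g=0$. For the last statement, put $t=0$ and use uniqueness for $n=2$.
\end{proof}

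\section{A polynomial normal form}

In this section $s<\infty$. For $c=(c_0,c_2,\dots,c_{s-1})$, with $c_0$ real, put
$$R_c(z,\zeta)=z\zeta+z^s+\zeta^s+\sum_{j=2}^{s-1}(c_jz^j+\bar c_j\zeta^j)-c_0 .$$

\begin{definition}
A flat manifold is in polynomial normal form of order $s$ if it is defined by
$R_{c(u)}$, where $c_0(u)=w$ and $c_2(u),\dots,c_{s-1}(u)$ vanish at $u=0$.
\end{definition}

In the following lemma $u$ is only a parameter, and it is not transformed.

\begin{lemma}\label{fibre}
Let $\rho=z\zeta+r(z,\zeta,u)$ be real, where $r(z,\zeta,0)-z^s-\zeta^s$ vanishes to
order $s+1$ and $s\geq3$. There are unique formal series $F(z,u)$ and $c(u)$, with
$F(0)=0$, $F_z(0)=1$, $c(0)=0$ and $c_0$ real, such that $\rho$ divides
$R_{c(u)}(F,F^*)$. They converge if $\rho$ does.
\end{lemma}

\begin{proof}
In this proof every component of $u$ has weight $s+1$, so that
$\wt(r-z^s-\zeta^s)>s$. Write $F=f_0(u)+zh$ with $h=1+\delta(z,u)$, and write the
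quotient as $hh^*+V$. Put $P=F^s+\sum_{j=2}^{s-1}c_jF^j$. The terms $z\zeta hh^*$
cancel, and we are left with
\begin{equation}\label{fib}
f_0\zeta h^*+\bar f_0zh+f_0\bar f_0+P+P^*-c_0-hh^*r-V(z\zeta+r)=0.
\end{equation}
The series $f_0$ and $c$ vanish at $u=0$, so their weight exceeds $s$. Also
$\wt\delta>0$. Hence in any solution $V$ is real and $\wt V>s-2$.

We apply Lemma \ref{conv} with $d=s$. The unknowns $\delta,f_0,c_j,c_0,V$ get the
weights $0,\ s-1,\ s-j,\ s,\ s-2$, respectively. The space $\cZ$ consists of the
real series of weight greater than $s$. Conditions (a) and (b) hold because
$s\geq3$, and
\begin{align*}
LY={}&\bar f_0z+f_0\zeta+\sum_{j=2}^{s-1}(c_jz^j+\bar c_j\zeta^j)-c_0\\
&+z^s\big((s-1)\delta-\delta^*\big)+\zeta^s\big((s-1)\delta^*-\delta\big)-Vz\zeta .
\end{align*}
Write $\delta=\delta_0(u)+z\delta_1(z,u)$. Modulo $z\zeta$ we have
$LY\equiv a+a^*-c_0$, where
$$a=\bar f_0z+\sum_{j=2}^{s-1}c_jz^j+\big((s-1)\delta_0-\bar\delta_0\big)z^s
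+(s-1)z^{s+1}\delta_1 .$$
The real linear map $\delta_0\mapsto(s-1)\delta_0-\bar\delta_0$ is invertible, since
$s\geq3$. So the terms of $LY$ not divisible by $z\zeta$ determine $f_0$, $c$ and
$\delta$, and the remaining terms determine $V$. Thus $L$ is bijective, and $L^{-1}$
preserves finiteness of the norm when all radii equal one.
\end{proof}

\begin{proposition}\label{poly}
Every real analytic manifold (\ref{M}) with finite Moser invariant $s$ is
biholomorphically equivalent to a real analytic manifold in polynomial normal form
of order $s$.
\end{proposition}

\begin{proof}
By Proposition \ref{harm} we may assume that $M=M(\rho_\varphi)$. Then
$\varphi(z,0)=az^s+\dots$ with $a\neq0$. Since $s>2$, a dilation
$(z,w)\mapsto(\lambda z,|\lambda|^2w)$ makes $a=1$. Lemma \ref{fibre} gives
convergent $F$, $c$ and $U$ with $R_{c(u)}(F,F^*)=U\rho_\varphi$. The coefficient of
$z\zeta$ shows that $U(0)=1$. Putting $z=\zeta=0$, we find $c_0(u)=w+O(|u|^2)$.
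Therefore $G(u)=(c_0(u),t)$ is real and invertible. The biholomorphism $(F,G)$ maps
$M$ to the polynomial normal form with coefficients $c_j\circ G^{-1}$.
\end{proof}

\section{Equivalence for finite Moser invariant}

The transformations between polynomial normal forms can now be listed.

\begin{proposition}\label{maps}
Let $M$ and $M'$ be in polynomial normal form of order $s$, with coefficients $c_j$
and $c_j'$. The formal equivalences from $M$ to $M'$ are exactly the invertible
formal maps
$$z'=\omega z,\qquad w'=w,\qquad t'=T(w,t),$$
where $\omega^s=1$, $T$ is real, $T(0)=0$, and
\begin{equation}\label{cj}
c_j(w,t)=\omega^j\,c_j'\big(w,T(w,t)\big),\qquad j=2,\dots,s-1.
\end{equation}
\end{proposition}

\begin{proof}
Such maps are clearly equivalences. Conversely, by Lemma \ref{real} an equivalence
has the form $(F(z,u),G(u))$, with $G=(G_0,T)$ real and
$$R_{c'\circ G}(F,F^*)=U\,R_c .$$
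Let $\omega=F_z(0)$, which is nonzero, and put $u=0$. The coefficient of $z\zeta$
gives $U(0)=|\omega|^2$, and the coefficient of $z^s$ gives $U(0)=\omega^s$. Since
$s>2$, it follows that $\omega^s=1$.

Put $c_0''=G_0$ and $c_j''=\omega^j\,c_j'\circ G$. Then both $(F/\omega,c'')$ and
$(z,c)$ solve the problem of Lemma \ref{fibre} for $\rho=R_c$. By uniqueness they
coincide.
\end{proof}

Thus $s$, together with the map $(c_2,\dots,c_{s-1})$ taken modulo (\ref{cj}), is a
complete invariant, both formal and biholomorphic.

\begin{corollary}\label{artin}
Let $M$ and $M'$ be real analytic manifolds of the form (\ref{M}) with finite Moser
invariant. Every formal equivalence from $M$ to $M'$ agrees, up to any prescribed
order, with a biholomorphic equivalence.
\end{corollary}

\begin{proof}
By Proposition \ref{poly} we may assume that both manifolds are in polynomial normal
form. For fixed $\omega$, the relations (\ref{cj}) are a finite system of real
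analytic equations for $T$. By Artin's theorem (\cite{A}), a formal solution of such
a system which vanishes at the origin agrees to any given order with a convergent
one. If this order is at least one, the resulting map is invertible.
\end{proof}

\begin{remark}
For $n=2$ there is no variable $t$. The convergent series $c_2(w),\dots,c_{s-1}(w)$
are then unique up to the action of the $s$-th roots of unity, and we recover the
theorem of \cite{HY} that all formal equivalences converge.
\end{remark}

\section{A normal form for symmetric manifolds}

We turn to $s=\infty$. Let $n=3$, so that $t$ is a single variable, and consider
manifolds $M(\rho_\varphi)$ with $\varphi=t\Phi(z,t)$, where $\Phi=z^2+\dots$ is even
in $z$. We will map the discs of $M$ to ellipses. This cannot be done
holomorphically in $(w,t)$, but it can be done after the blow-up
$$w=tx .$$
The new variable $x$ is fixed by $*$. For a series $\Gamma(x,t)$ with $\Gamma(0)=1$,
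put
$$Q_\Gamma(z,\zeta,x,t)=z\zeta+t\big(\Gamma z^2+\bar\Gamma\zeta^2-x\big).$$
We need the direction in which $\Gamma$ is prescribed and the manifold is unknown.

\begin{proposition}\label{ell}
For every such $\Gamma$ there are unique formal series $\Phi(z,t)$ and $h(z,x,t)$,
both even in $z$, with $\Phi(0,t)=0$, $h(0)=1$ and $h(0,x,t)$ real, such that
\begin{equation}\label{Q}
z\zeta+t(\Phi+\Phi^*-x)\quad\text{divides}\quad Q_\Gamma(zh,\zeta h^*,x,t)
\end{equation}
in $\C[[z,\zeta,x,t]]$. They converge if $\Gamma$ does.
\end{proposition}

\begin{proof}
At $t=0$ the quotient in (\ref{Q}) must equal $hh^*$, so we write it as $hh^*+tV$.
After division by $t$, condition (\ref{Q}) becomes
\begin{multline}\label{QQ}
\Gamma z^2h^2+\bar\Gamma\zeta^2(h^*)^2-x-hh^*(\Phi+\Phi^*-x)\\
-V\big(z\zeta+t(\Phi+\Phi^*-x)\big)=0 .
\end{multline}
In this proof $z,\zeta,t$ have weight one and $x$ has weight two. Write $h=1+\delta$
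and $\Phi=z^2+\psi$. In any solution, the terms of weight two show that $\wt\psi>2$
and $V(0)=0$. Moreover, $V$ is real and invariant under
$(z,\zeta)\mapsto(-z,-\zeta)$.

We apply Lemma \ref{conv} with $d=2$, giving $\delta,\psi,V$ the weights $0,2,0$. The
space $\cZ$ consists of the real series of weight greater than two which are
invariant under $(z,\zeta)\mapsto(-z,-\zeta)$ and vanish for $z=\zeta=x=0$.
Conditions (a) and (b) hold, and
$$LY=2z^2\delta+2\zeta^2\delta^*-(\delta+\delta^*)(z^2+\zeta^2-x)-\psi-\psi^*
-Vz\zeta .$$
Write $\delta=\delta_0(x,t)+z^2\delta_1(z,x,t)$, with $\delta_0$ real, and
$\psi=z^2\psi_1(z,t)$. Modulo $z\zeta$,
$$LY\equiv 2x\delta_0+z^2a+\zeta^2a^*,\qquad a=(x+z^2)\delta_1-\psi_1 .$$
Modulo $z\zeta$, every element of $\cZ$ has this form, with a unique real $\delta_0$
and a unique even $a(z,x,t)$. Division of $a$ by $x+z^2$, with respect to $x$,
determines $\delta_1$ and $\psi_1$. The terms divisible by $z\zeta$ then determine
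$V$. Give $x$ radius two and the other variables radius one. The division preserves
finiteness of the norm, by the argument of Lemma \ref{div}.
\end{proof}

For convergent $\Gamma$ we denote the manifold $M(\rho_{t\Phi})$ by $M_\Gamma$. It has
$\gamma=0$ and $s=\infty$ at the origin. Let $t_0\neq0$ be real and small. By
(\ref{Q}), the map
\begin{equation}\label{T}
T_\Gamma(z,w,t)=\big(z\,h(z,w/t,t),\ w,\ t\big)
\end{equation}
is biholomorphic near $(0,0,t_0)$, and takes $M_\Gamma$ to the manifold
\begin{equation}\label{E}
w=z\bar z+\gamma(u)z^2+\bar\gamma(u)\bar z^2,\qquad u\ \text{real},
\end{equation}
with $\gamma(w,t)=t\,\Gamma(w/t,t)$.

Maps between manifolds (\ref{E}) are described by the theory of Moser and Webster
(\cite{MW}). We give a proof of the statement we need, for any $n$ and complex valued
$\gamma$.

\begin{lemma}\label{mw}
Consider two manifolds (\ref{E}), with holomorphic coefficients $\gamma$ and $\gamma'$,
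near real points $(0,u_0)$ and $(0,u_0')$ at which $w=0$. Assume that $|\gamma(u_0)|$
and $|\gamma'(u_0')|$ lie in $(0,\frac12)$. Let $(F(z,u),G(u))$, with $G$ real, be a
biholomorphic equivalence of these germs. Then $F=c(u)z$ and
$$c\cdot(\gamma'\circ G)=\bar c\,\gamma .$$
\end{lemma}

\begin{proof}
Let $\mu(u)$ be the root of $\gamma\mu^2+\mu+\bar\gamma=0$ with $0<|\mu(u_0)|<1$.
Substitute $z=\xi+\mu\eta$ and $\zeta=\eta+\bar\mu\xi$. The complexification becomes
$w=\kappa(u)\xi\eta$, with $\kappa(u_0)\neq0$. Its projections to $(z,u)$ and to
$(\zeta,u)$ are two-sheeted, with covering involutions
$$\tau(\xi,\eta)=(\mu\eta,\ \xi/\mu),\qquad
\tau^*(\xi,\eta)=(\eta/\bar\mu,\ \bar\mu\xi).$$
Their composition $\tau\circ\tau^*$ fixes $u$ and sends $(\xi,\eta)$ to
$(\lambda\xi,\eta/\lambda)$, where $\lambda=\mu\bar\mu$. The same holds for the second
manifold, and the complexified map $(F,F^*,G)$ intertwines the involutions.

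By division, the pullback of $\xi'$ has a unique expansion
$$\sum_{k\geq0}a_k(u)\xi^k+\sum_{k>0}a_{-k}(u)\eta^k .$$
Composition with $\tau\circ\tau^*$ multiplies it by $\lambda'\circ G$. Hence
$a_k\,(\lambda^k-\lambda'\circ G)=0$ for every integer $k$. At the base points
$\lambda$ and $\lambda'$ lie in $(0,1)$, so at most one $a_k$ is nonzero, and its index
is positive. Since $d\xi'\neq0$, this index is one. Thus $\xi'=c(u)\xi$, and likewise
$\eta'=\tilde c(u)\eta$. The function $F=\xi'+\mu'\eta'$ is invariant under $\tau$,
which forces $F=cz$.

For fixed $u$ with $w\neq0$, the map $(z,\zeta)\mapsto(cz,\bar c\zeta)$ takes a piece
of one nondegenerate conic into the other. So their equations are proportional, and
the coefficients of $z\zeta$ and $z^2$ give the last assertion.
\end{proof}

\section{Equivalence for infinite Moser invariant}

Let $\mathcal G$ be the set of real formal series $a(t)=1+\sum_{k\geq1}a_kt^k$ such
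that $|a_k|\leq C^kk!$ for some $C\geq1$. For $a\in\mathcal G$, let $a_{jk}$ be the
coefficient of $t^k$ in $a^j$, and define
$$\theta_a(x,t)=\sum_{0\leq k<j}\frac{a_{jk}}{j!}\,x^jt^k .$$
For $k<j$ we have
$$|a_{jk}|\leq \binom{j+k-1}{k}C^kk!\leq 4^jC^kj!,$$
so $\theta_a$ converges. The terms of $e^{xa(t)}-1$ omitted from $\theta_a$ are those
with $1\leq j\leq k$. Therefore
\begin{equation}\label{theta}
\theta_a(x,t)=e^{xa(t)}-1+\beta_a(tx,t)
\end{equation}
for a real formal series $\beta_a(w,t)$ with $\beta_a(0)=0$.

Put $\Gamma_a=\exp(i\theta_a)$. We write $Q_a,h_a,T_a,M_a$ for the objects which
Section 6 attaches to $\Gamma_a$, and $\rho_a$ for the defining function of $M_a$. For
$n\geq3$, the product $M_a\times\R^{n-3}\subset\C^n$ is real analytic, with $\gamma=0$
and $s=\infty$ at the origin.

\begin{proposition}\label{main}
Let $n\geq3$ and $a,b\in\mathcal G$. The germs $M_a\times\R^{n-3}$ and
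$M_b\times\R^{n-3}$ at the origin are formally equivalent. They are biholomorphically
equivalent if and only if $a/b$ converges.
\end{proposition}

\begin{proof}
We first construct the equivalence, for which it suffices to take $n=3$. Let $v=a/b$
and $\beta(w,t)=\beta_a(w,t)-\beta_b(vw,t)$. By (\ref{theta}),
\begin{equation}\label{rel}
\theta_a(x,t)=\theta_b(vx,t)+\beta(tx,t).
\end{equation}
Put $\ell(w,t)=\sqrt{v}\,\exp(i\beta/2)$, and define the formal transformation
$$S(z,w,t)=(\ell z,\ vw,\ t).$$
Since $\ell\bar\ell=v$, the identity (\ref{rel}) gives
\begin{equation}\label{QS}
Q_b(\ell z,\bar\ell\zeta,vx,t)=v\,Q_a(z,\zeta,x,t).
\end{equation}

The formal manifold $S^{-1}(M_b)$ is flat, with defining function
$v^{-1}\rho_b(\ell z,\bar\ell\zeta,vw,t)$. It satisfies all the hypotheses of Corollary
\ref{sym}. So there is a formal equivalence $H=(zp(z,w,t),w,t)$ from some
$M(\rho_{t\hat\Phi})$ to $S^{-1}(M_b)$, where $\hat\Phi$ and $p$ are even in $z$,
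$\hat\Phi(0,t)=0$, $p(0,w,t)$ is real and $p(0)=1$. Substitute $w=tx$, and put
$$Z=\ell zp,\qquad \hat h=p\cdot h_b(Z,vx,t).$$
Then $\hat h$ is even in $z$, $\hat h(0,x,t)$ is real and $\hat h(0)=1$. By (\ref{QS}),
$$v\,Q_a(z\hat h,\zeta\hat h^*,x,t)
=Q_b\big(Zh_b(Z,vx,t),\ Z^*\bar h_b(Z^*,vx,t),\ vx,\ t\big).$$
By (\ref{Q}) the right hand side is divisible by $\rho_b(Z,Z^*,vtx,t)$, and by the
choice of $H$ this is divisible by $z\zeta+t(\hat\Phi+\hat\Phi^*-x)$. Hence
$(\hat\Phi,\hat h)$ solves the problem of Proposition \ref{ell} for $\Gamma_a$. By
uniqueness, $M(\rho_{t\hat\Phi})=M_a$. Thus $S\circ H$ is a formal equivalence from
$M_a$ to $M_b$.

Suppose that $v$ converges. Then $\beta(tx,t)$ converges, by (\ref{rel}). The
coefficient of $w^jt^k$ in $\beta$ is the coefficient of $x^jt^{j+k}$ in this series,
so $\beta$ converges. Hence $S$ converges, and so does $H$, by Proposition \ref{harm}.

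Conversely, suppose that the two products are biholomorphically equivalent. Write
$u=(w,t,y)$ with $y\in\C^{n-3}$. By Lemma \ref{real} the equivalence has the form
$(F(z,u),G(u))$, where $G=(w',t',y')$ is real and $F_z(0)\neq0$. On both manifolds the
set of complex tangents is given by $z=w=0$, and $w>0$ at all other points near the
origin. Therefore
$$w'=w\,q(u),\qquad q(0)>0 .$$

Choose a real point $u_0=(0,t_0,y_0)$ close to the origin with $t_0\neq0$ and
$t'(u_0)\neq0$. This is possible because $G$ is invertible and preserves $\{w=0\}$.
Near $(0,u_0)$, Lemma \ref{mw} applies to $T_b\circ(F,G)\circ T_a^{-1}$, where $T_a$
and $T_b$ act trivially on $y$. So the first component of this map is $c(u)z$. It
follows that $F(0,u)=0$ and
$$c(u)\,h_a(0,w/t,t)=h_b(0,w'/t',t')\,F_z(0,u).$$
The two factors $h_a$, $h_b$ here are real. Hence
$$c/\bar c=F_z(0,u)/\bar F_z(0,u)=\exp\big(i\alpha(u)\big),$$
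where $\alpha$ is real and holomorphic near $u=0$. The conclusion of Lemma \ref{mw} now
reads
\begin{equation}\label{inv}
t'\exp\big(i\theta_b(w'/t',t')+i\alpha(u)\big)=t\exp\big(i\theta_a(w/t,t)\big).
\end{equation}
Taking absolute values at real points, we get $t'=\iota t$ with $\iota=\pm1$.

Put $w=tx$. Then $w'/t'=\iota x\,q(tx,t,y)$, so both sides of (\ref{inv}) are
holomorphic in a polydisc centred at $(x,t,y)=0$. We may assume that $u_0$ was chosen
with $(0,t_0,y_0)$ in this polydisc. Then (\ref{inv}) holds throughout it, and
$$\theta_b(\iota xq,\iota t)-\theta_a(x,t)+\alpha(tx,t,y)$$
is constant. Set $y=0$ and $A(x,t)=\iota\,q(tx,t,0)\,b(\iota t)$. By (\ref{theta}),
\begin{equation}\label{exp}
e^{xA(x,t)}-e^{xa(t)}\in\R[[tx,t]].
\end{equation}

In an element of $\R[[tx,t]]$, the coefficient of $t^k$ is a polynomial in $x$ of
degree at most $k$. At $t=0$, (\ref{exp}) says that $e^{\iota q(0)x}-e^x$ is constant.
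Hence $\iota=1$ and $q(0)=1$. Suppose that $A\neq a$, and let $P(x)t^k$, $k\geq1$, be
the term of lowest order in $t$ in $A-a$. Then $P$ is a nonzero polynomial, and the
coefficient of $t^k$ in (\ref{exp}) is $xP(x)e^x$. This is not a polynomial, a
contradiction. Therefore $A=a$. Putting $x=0$, we find that $a/b=q(0,t,0)$ converges.
\end{proof}

\begin{corollary}
For every $n\geq3$ there is a family, parametrized by $\R$, of germs of real analytic
$n$-dimensional submanifolds of $\C^n$ at an elliptic complex tangent, such that any two
members are formally equivalent and no two are biholomorphically equivalent.
\end{corollary}

\begin{proof}
Let $K(t)=\sum_{k\geq1}k!\,t^k$, and take $a=1+\lambda K$ for $\lambda\in\R$. Suppose
that $v=(1+\lambda K)/(1+\lambda'K)$ converges for some $\lambda\neq\lambda'$. Then
$K=(v-1)/(\lambda-\lambda'v)$, and the denominator does not vanish at the origin. So $K$
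would converge, which is false. The claim follows from Proposition \ref{main}.
\end{proof}

In particular, the hypothesis $s<\infty$ in Corollary \ref{artin} cannot be omitted in
any dimension $n\geq3$.

\end{document}
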